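\documentclass[12pt,leqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[T1]{fontenc}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks,citecolor=red]{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\D}{\mathcal D}
\newcommand{\G}{\mathcal G}
\newcommand{\V}{\mathcal V}
\newcommand{\x}{\mathbf x}
\newcommand{\bb}{\mathfrak b}
\newcommand{\hh}{\mathfrak h}
\newcommand{\sz}{\mathfrak s}
\newcommand{\W}{\mathsf W}
\newcommand{\NN}{\mathsf N}
\newcommand{\ep}{\varepsilon}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\BMO}{\mathrm{BMO}}
\newcommand{\CMO}{\mathrm{CMO}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\osc}{osc}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\renewcommand{\thetheorem}{\Alph{theorem}}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
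\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}

\title[Compact $T(1)$ theorem under H\"ormander's condition]{Multilinear Compact $T(1)$ Theorem under H\"ormander's Condition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the $T(1)$ theorem for linear and multilinear singular integrals whose kernels satisfy only H\"ormander's integral condition. When the tails of H\"ormander's integral vanish uniformly, testing conditions also characterize compactness. This covers every Dini kernel. An example shows that the compactness criterion fails without the tail condition, and fails for every modulus of continuity which is not Dini.
\end{abstract}

\maketitle

\section{Introduction}

Let $m\ge1$, and let $\Lambda$ be a continuous $(m+1)$-linear form on $C_c^\infty(\R^d)$ which is given off the diagonal by a kernel $K$. For $\x=(x_0,\dots,x_m)$ write $\diam\x=\max_{i,j}|x_i-x_j|$. Let $\Delta_h^j$ be the difference operator in $x_j$, and let $\mathrm d\hat x_j$ denote integration in the other $m$ variables. We measure the regularity of $K$ by
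\begin{equation}\label{e:h}
\hh_K(R)=\max_{0\le j\le m}\ \sup_{x_j,h\in\R^d}\ \int_{\diam\x\ge R|h|}|\Delta_h^jK(\x)|\dd\hat x_j,\qquad R\ge2,
\end{equation}
and call $\Lambda$ a \emph{H\"ormander form} if $\hh_K(2)<\infty$. For $m=1$ this is H\"ormander's condition \cite{Hor} on $K$ and its transpose. Let $\Lambda^{*,j}$ be $\Lambda$ with the arguments $0$ and $j$ exchanged, and define the operators $T^{*,j}$ and their symbols by
\[
\ip{f_0}{T^{*,j}(f_1,\dots,f_m)}=\Lambda^{*,j}(f_0,\dots,f_m),\qquad \bb_j=T^{*,j}(1,\dots,1),\qquad T=T^{*,0}.
\]
A $T(1)$ theorem uses the symbols, together with the values of $\Lambda$ on bump functions, to decide whether
\begin{equation}\label{e:p}
|\Lambda(f_0,\dots,f_m)|\le C\prod_{j=0}^m\|f_j\|_{p_j},\qquad 1<p_j\le\infty,\quad \sum_{j=0}^m\frac1{p_j}=1.
\end{equation}
A compact $T(1)$ theorem decides in the same way whether $T:L^{p_1}\times\dots\times L^{p_m}\to L^{p_0'}$ is compact. The aim of this paper is to prove both for H\"ormander forms.

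For H\"older continuous kernels, the boundedness theorem is due to David and Journ\'e \cite{DJ}, with multilinear versions in \cite{CJ,GT}. For kernels with a modulus of continuity $\omega$, the best hypothesis was for a long time
\begin{equation}\label{e:half}
\int_0^1\omega(t)\Big(1+\log\frac1t\Big)^{1/2}\frac{\mathrm dt}t<\infty;
\end{equation}
see \cite{Fig,DYY,GH}, and \cite{AMV} for $m\ge2$. Very recently K.~Li \cite{KLi} removed the logarithm when $m=1$, reaching the Dini condition. H\"ormander's condition is weaker still. It suffices for convolution operators \cite{BCP}, and whether it suffices in general is recorded as an open problem in \cite{Yang}.

The compactness theory begins with Villarroya \cite{Vil} and was simplified in \cite{MS,BLOT}. Fragkos, Green and Wick \cite{FGW} characterized the compact $m$-linear Calder\'on--Zygmund operators with H\"older kernels, and theirs is the theorem we extend. For $m=2$, Cao, Liu, Si and Yabuta \cite{CLSY} added weighted and endpoint statements, and J.~Li \cite{JLi} treated compact kernels satisfying \eqref{e:half}.

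We go beyond these results in two ways. First, we prove the boundedness theorem for every H\"ormander form, with no pointwise assumption and no size assumption on $K$. The case $m=1$ answers the problem in \cite{Yang}. Second, we prove the compactness theorem for every $m$ under the single additional hypothesis
\begin{equation}\label{e:tail}
\lim_{R\to\infty}\hh_K(R)=0,
\end{equation}
which all Dini kernels satisfy. This is optimal: the criterion fails without \eqref{e:tail}, and it fails for every modulus $\omega$ with $\int_0^1\omega(t)\dd t/t=\infty$.

To state the testing conditions, fix an even, nonnegative $\varphi\in C_c^\infty((-1,1)^d)$ with integral one. For $z=(w,t)\in\R^d\times(0,\infty)$ put $\varphi_z=t^{-d}\varphi((\cdot-w)/t)$, and write $z\to\infty$ when $z$ leaves every compact subset of the half space. Set
\[
K_t(\x)=\Lambda(\varphi_{(x_0,t)},\dots,\varphi_{(x_m,t)}),\qquad
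\W_\Lambda^M(z)=t^{md}\sup\big\{|K_t(\x)|:\max_j|x_j-w|\le Mt\big\}.
\]

\begin{theorem}\label{thm:intro}
Let $\Lambda$ be a H\"ormander form.
\begin{itemize}
\item[(i)] The bound \eqref{e:p} holds for some tuple of exponents if and only if
\[
A:=\hh_K(2)+\sup_z\W^{20}_\Lambda(z)+\max_j\|\bb_j\|_{\BMO}<\infty.
\]
In that case it holds for every tuple, with $C\lesssim A$.
\item[(ii)] Assume $A<\infty$ and \eqref{e:tail}. Then $T$ is compact for some tuple, or equivalently for every tuple, if and only if each $\bb_j$ belongs to $\CMO$ and $\lim_{z\to\infty}\W^M_\Lambda(z)=0$ for each $M\ge1$.
\end{itemize}
\end{theorem}

The difficulty is that the supremum in \eqref{e:h} stands outside the sum over scales. The roughness of $K$ may therefore sit at different scales at different points, and it might concentrate where the inputs oscillate unusually fast. The martingale inequality of \S\ref{s:mart}, which is the main new ingredient, rules this out. After the preliminaries of \S\ref{s:forms}, we prove that inequality and use it in \S\ref{s:local} to estimate $\Lambda$ on bounded functions supported in a cube. Boundedness follows in \S\ref{s:reg}. The full characterization of compactness, Theorem \ref{thm:all}, is in \S\ref{s:all}, together with weighted and endpoint conclusions for Dini kernels and the example showing optimality.

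\section{H\"ormander forms}\label{s:forms}

This section introduces the local quantities that we will estimate and relates them to the hypotheses and conclusions of Theorem \ref{thm:intro}.

\subsection{Notation and definitions}
We use the maximum norm on $\R^d$. The cube $Q_z=w+[-t,t)^d$ is identified with $z=(w,t)$, which gives a meaning to $Q\to\infty$. Its side length is $\ell(Q)$ and its center is $c_Q$. We write $\osc_Qg$ and $\osc_{Q,2}g$ for the $L^1$ and $L^2$ mean oscillations of $g$ on $Q$. The space $\CMO$ is the closure of $C_c^\infty$ in $\BMO$. By Uchiyama's theorem \cite{Uch} and the John--Nirenberg inequality, $b\in\BMO$ lies in $\CMO$ if and only if either oscillation tends to $0$ as $Q\to\infty$. Fix $\theta\in C_c^\infty((-2,2)^d)$ with $0\le\theta\le1$ and $\theta=1$ on $[-1,1]^d$, and let $\theta_\ep=\theta(\ep\,\cdot)$. Implicit constants depend only on $d,m,\varphi,\theta$ and the exponents, unless stated otherwise.

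\begin{definition}
A \emph{H\"ormander form} is a continuous $(m+1)$-linear form $\Lambda$ on $C_c^\infty(\R^d)$ such that
\begin{equation}\label{e:rep}
\Lambda(f_0,\dots,f_m)=\int K(\x)\prod_jf_j(x_j)\dd\x\qquad\text{whenever }\bigcap_j\operatorname{supp}f_j=\varnothing,
\end{equation}
where $K$ is a Borel function, locally integrable on $\{\diam\x>0\}$, with $\hh_K(2)<\infty$. For $g\in C_c^\infty$ with mean zero,
\[
\ip g{\bb_j}=\lim_{\ep\to0}\Lambda^{*,j}(g,\theta_\ep,\dots,\theta_\ep).
\]
\end{definition}
The limit exists by the cancellation of $g$, \eqref{e:h} and dominated convergence. For the same reason, any uniformly bounded cutoffs which eventually equal $1$ on each compact set give the same limit.

We call $\Lambda$ \emph{locally bounded} if for each cube $Q$ it satisfies \eqref{e:p} with all $p_j=m+1$ on functions supported in $Q$, with a constant depending on $Q$. Such a form extends to $L_c^\infty$, where \eqref{e:rep} persists by mollification, and we set
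\[
\NN_\Lambda(Q)=|Q|^{-1}\sup\{|\Lambda(f_0,\dots,f_m)|:|f_j|\le1_Q\}.
\]
We call $\Lambda$ \emph{bounded} if moreover \eqref{e:p} holds on $L_c^\infty$ for every tuple $\mathbf p=(p_0,\dots,p_m)$. The best constant is $\|\Lambda\|_{\mathbf p}$, and
\[
\|\Lambda\|_{\BMO}=\max_j\sup\{\|T^{*,j}(f_1,\dots,f_m)\|_{\BMO}:f_i\in L_c^\infty,\ |f_i|\le1\}.
\]

\subsection{Local testing quantities}
For $Q=Q_z$ with side length $\ell$ and $v\in\mathbb Z$, define
\begin{align*}
s_v(Q)&=\max_j\sup_{x_j\in Q}\int_{2^v\ell<\diam\x\le2^{v+1}\ell}|K|\dd\hat x_j,\qquad \sz_K=\sup_{Q,v}s_v(Q),\\
H(Q)&=\max_j\sup_{x_j,\,x_j+h\in Q}\int_{\diam\x\ge2\ell}|\Delta_h^jK|\dd\hat x_j\le\hh_K(2),\\
\kappa_\Lambda(Q)&=H(Q)+\sum_{v\le2}2^{v/2}s_v(Q)+\max_j\osc_{Q,2}\bb_j+t^{md}|\Lambda(\varphi_z,\dots,\varphi_z)|.
\end{align*}

\begin{lemma}\label{l:size}
Let $A$ be as in Theorem \ref{thm:intro}, and assume $A<\infty$. Then $\sz_K\lesssim A$. If in addition \eqref{e:tail} holds, all $\bb_j\in\CMO$, and $\W^M_\Lambda(z)\to0$ for every $M$, then $\kappa_\Lambda(Q)\to0$ as $Q\to\infty$.
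\end{lemma}

\begin{proof}
Fix $j$, $x_j$ and $t>0$. The set of $\x$ with this $j$th coordinate and $10t<\diam\x\le20t$ is covered by $O(1)$ boxes $\mathbf B=\prod_iQ_{(y_i,t)}$ centered at points $\mathbf y$ of the set. On $\mathbf B$ we have $\diam\x\ge8t$. Changing one variable at a time shows that the mean of $|K(\x)-K(\x')|$ over $\mathbf B\times\mathbf B$ is $O(t^{-md}\hh_K(2))$. Since $K_t(\mathbf y)$ is an average of $K$ over $\mathbf B$ with density $O(|\mathbf B|^{-1})$,
\[
\int_{\mathbf B}|K|\lesssim t^d\hh_K(2)+|\mathbf B||K_t(\mathbf y)|\lesssim t^dA.
\]
Now integrate the inequality
\begin{equation}\label{e:freeze}
|K(\x)|\le|\Delta_h^jK(\x)|+|K(x_0,\dots,x_j+h,\dots,x_m)|
\end{equation}
in $\hat x_j$ over the slice of $\mathbf B$, and average over $|h|<t$. This gives $\sz_K\lesssim A$.

For the second statement, let $Q_n\to\infty$. Translate and dilate so that $Q_n$ becomes the unit cube, and let $K^{(n)}$ be the rescaled kernel, which has the same function $\hh_K$. Let $\Omega$ be a compact set off the diagonal. For small $t$, changing one variable at a time gives
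\[
\int_\Omega|K^{(n)}-K_t^{(n)}|\le C_\Omega\,\hh_K(c_\Omega/t).
\]
For fixed $t$, the hypothesis on $\W_\Lambda^M$ says that $K^{(n)}_t\to0$ uniformly on $\Omega$. Hence $K^{(n)}\to0$ in $L^1(\Omega)$. Averaging \eqref{e:freeze} over $|h|<t$ gives, for fixed $v$, small $t$ and suitable $\Omega$,
\[
s_v(Q_n)\le\hh_K(2^v/t)+t^{-d}\int_\Omega|K^{(n)}|.
\]
Thus $s_v(Q)\to0$ for every $v$, and the sum in $\kappa_\Lambda$ tends to zero by dominated convergence. So does $H(Q)$, because $H(Q)\le\hh_K(2^n)+2\sum_{v=-1}^ns_v(Q)$ for all $n\ge1$. The other two terms tend to zero by hypothesis.
\end{proof}

\begin{lemma}\label{l:test}
Let $\Lambda$ be locally bounded with $\sz_K<\infty$ and all $\bb_j\in\BMO$. If $g$ is bounded and supported in a cube $Q$, then
\begin{equation}\label{e:test}
|\Lambda^{*,j}(g,1_Q,\dots,1_Q)|\lesssim\kappa_\Lambda(Q)|Q|^{1/2}\|g\|_2.
\end{equation}
If $J_0,\dots,J_m$ belong to one generation of a dyadic grid and their union has diameter at most $8\ell(J_0)$, then
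\begin{equation}\label{e:near}
|\Lambda(1_{J_0},\dots,1_{J_m})|\lesssim\kappa_\Lambda(J_0)|J_0|.
\end{equation}
\end{lemma}

\begin{proof}
By symmetry take $j=0$, and let $\ell=\ell(Q)$. If $x_0\in Q$ and $\hat x_0\notin Q^m$, then $\diam\x\ge\operatorname{dist}(x_0,\partial Q)$. The shell defining $s_v(Q)$ therefore contributes only for $x_0$ in a set of measure $O(2^v|Q|)$, and
\begin{equation}\label{e:hardy}
\Big\|\int_{\hat x_0\notin Q^m,\ \diam\x\le8\ell}|K|\dd\hat x_0\Big\|_{L^2(Q)}\lesssim\kappa_\Lambda(Q)|Q|^{1/2}.
\end{equation}
In particular, by shrinking the cube slightly and passing to the limit, \eqref{e:rep} holds when $f_0$ is supported in a cube and another $f_i$ vanishes on it.

Let $g$ be smooth, of mean zero, and supported in the interior of $Q$. Then $\ip g{\bb_0}-\Lambda(g,1_Q,\dots,1_Q)=\ip gG$, where
\[
G(x_0)=\int_{(5Q)^m\setminus Q^m}K\dd\hat x_0+\int_{\R^{md}\setminus(5Q)^m}\big(K(x_0,\hat x_0)-K(c_Q,\hat x_0)\big)\dd\hat x_0 .
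\]
The first term is controlled by \eqref{e:hardy} and the second by $H(Q)$. By density, \eqref{e:test} holds for all $g$ of mean zero.

It remains to check \eqref{e:test} for $g=\phi^{m+1}$, where $\phi=t^d\varphi_z$ and $Q=Q_z$. We use the argument of Meyer's commutation lemma. In
\[
\Lambda(\phi,\dots,\phi)-\Lambda(\phi^{m+1},1_Q,\dots,1_Q),
\]
split each argument according to the partition of $Q$ into $n^d$ equal cubes $J$. Since $\phi$ is constant on $J$ up to $O(1/n)$, the terms in which all cubes coincide contribute at most $C_{\Lambda,Q}\sum_J|J|/n$, which tends to zero. The other terms form an integral of $K(\x)\phi(x_0)\big(\prod_{i\ge1}\phi(x_i)-\phi(x_0)^m\big)$ over a subset of $Q^{m+1}$. The last factor is $O(\diam\x/\ell)$, so this integral is $O(\kappa_\Lambda(Q)|Q|)$. So is $\Lambda(\phi,\dots,\phi)$, and \eqref{e:test} follows.

Finally, \eqref{e:near} follows from \eqref{e:test} if the cubes coincide, and from \eqref{e:hardy} otherwise.
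\end{proof}

The next lemma passes from local to global estimates. The interpolation scheme goes back to Christ and Journ\'e \cite{CJ}.

\begin{lemma}\label{l:global}
Let $\Lambda$ be a bounded H\"ormander form and $R\ge2$. For $f_i\in L_c^\infty$ with $|f_i|\le1$,
\begin{equation}\label{e:osc}
\osc_QT^{*,j}(f_1,\dots,f_m)\lesssim R^d\NN_\Lambda(3RQ)+\hh_K(R).
\end{equation}
Moreover $\|\Lambda\|_{\mathbf p}\lesssim\|\Lambda\|_{\BMO}\lesssim R^d\sup_Q\NN_\Lambda(Q)+\hh_K(R)$ for every $\mathbf p$.
\end{lemma}

\begin{proof}
Replacing each $f_i$ by $f_i1_{3RQ}$ changes $T^{*,j}(f_1,\dots,f_m)$ on $Q$ by an integral over a region where $\diam\x\ge R\ell(Q)$. That integral oscillates by at most $\hh_K(R)$ on $Q$. This proves \eqref{e:osc} and the bound for $\|\Lambda\|_{\BMO}$.

Freeze all but two arguments of $\Lambda$ at functions in $L_c^\infty$ bounded by $1$. The resulting linear operator $S$ is bounded on $L^2$, and both $S$ and its transpose map $L_c^\infty$ to $\BMO$ with norm at most $\|\Lambda\|_{\BMO}$. Interpolation between $L^2$ and $\BMO$ \cite{FS} gives
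\[
\|S\|_{L^p\to L^p}+\|S\|_{L^{p'}\to L^{p'}}\lesssim\|S\|_{L^2\to L^2}^{2/p}\|\Lambda\|_{\BMO}^{1-2/p},\qquad 2<p<\infty.
\]
The left side dominates $\|S\|_{L^2\to L^2}$ by the Riesz--Thorin theorem. Hence $\|S\|_{L^p\to L^p}\lesssim\|\Lambda\|_{\BMO}$ for all $1<p<\infty$. This is the claim for tuples with exactly two finite exponents. Every admissible $(1/p_j)_j$ is a convex combination of the points given by such tuples, so multilinear interpolation finishes the proof.
\end{proof}

\section{A martingale inequality}\label{s:mart}

In this section we show that H\"ormander's condition allows certain unbounded weights to be inserted at no cost.

\subsection{Weights which depend on the future}
Let $(\G_t)_{t\in\R}$ be a filtration on a finite probability space, with conditional expectations $\E_t$. We are given finitely many random vectors $k_s$ in a normed space, each with a \emph{birth time} $\beta_s\in\R$. For an interval $L$ put
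\[
D_L(t)=\sum_{\beta_s\in L}\|k_s-\E_tk_s\|.
\]
The role of H\"ormander's condition is played by the pointwise assumption
\begin{equation}\label{e:V}
D_{(-\infty,t]}(t)\le V_t,\qquad V_t\text{ is $\G_t$-measurable},\qquad \V=\int_\R\E V_t\dd t<\infty.
\end{equation}
Below, $L$ ranges over the half-open dyadic intervals of $\R$, and
\[
L(r)=\inf L+r|L|,\qquad D_L^r=D_L(L(r)),\qquad W_L^r=[L(r),L(2r)].
\]

\begin{lemma}\label{l:basic}
Let $r\ge2$. Let $a_t\ge0$ be a random step function of $t$ with $\E_ta_t=1$, and put $\mu(S)=\int_Sa_t\dd t$. Then, with absolute constants,
\begin{equation}\label{e:basic}
\sum_L|L|\,\E D_L^r\lesssim\frac{\V}r,\qquad \sum_L\E\big[\mu(W_L^r)D_L^r\big]\lesssim\V.
\end{equation}
\end{lemma}

\begin{proof}
If $\beta_s\in L$ and $t\in[L(3r/4),L(2r)]$, then $r|L|/4\le t-\beta_s\le2r|L|$. So a given pair $(s,t)$ arises from at most four intervals $L$, and \eqref{e:V} gives
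\begin{equation}\label{e:overlap}
\sum_L\int_{L(3r/4)}^{L(2r)}\E[a_tD_L(t)]\dd t\le4\int\E[a_tV_t]\dd t=4\V.
\end{equation}
For $t\le L(r)$ we have $\E D_L^r\le2\E D_L(t)$. Averaging over $t\in[L(3r/4),L(r)]$ and using \eqref{e:overlap} with $a_t=1$ proves the first bound. For $t\in W_L^r$,
\[
D_L^r\le D_L(t)+\sum_{\beta_s\in L}\|\E_t(k_s-\E_{L(r)}k_s)\|\le D_L(t)+\E_tD_L^r,
\]
so $\E[a_tD_L^r]\le\E[a_tD_L(t)]+\E D_L^r$. Integrate over $W_L^r$, sum in $L$, and apply \eqref{e:overlap} and the first bound.
\end{proof}

We now choose $a_t$ so that $\mu$ is large just before prescribed rare events. The construction is a conservative multiplicative cascade in the sense of Mandelbrot (compare \cite{KP}), with splitting weights borrowed from reservoir sampling.

\begin{lemma}\label{l:rare}
Let $B\ge8$ be a power of $2$, and let $A_L\in\G_{L(8)}$ satisfy $\E_{L(4)}1_{A_L}\le1/B$. Then
\[
\sum_L|L|\,\E[1_{A_L}D_L^2]\lesssim\frac{\log B}B\,\V.
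\]
\end{lemma}

\begin{proof}
Let $R=4B^2$. Split the dyadic lengths into $\log_2R$ geometric progressions of ratio $R$. It suffices to obtain the bound $O(\V/B)$ for the intervals of lengths $\ell_0R^j$, $0\le j<J$, uniformly in $\ell_0$ and $J$. We consider only these $L$.

\emph{The cascade.} Fix $y\in[0,\ell_0R^J)$. The \emph{grid intervals} are $y+\ell_0R^j[v,v+1)$ with $v\in\mathbb Z$ and $0\le j\le J$. Those with $j\ge1$ have $R$ children, numbered $1,\dots,R$ from left to right. A child is \emph{active} if its number is a multiple of $8$ in $[R/2,3R/4]$. Let $S(L)$ be the grid interval of length $|L|$ whose left endpoint lies in $[L(2),L(3))$. Every grid interval with $j<J$ equals $S(L)$ for exactly one $L$. For $S=S(L)$ put
\[
\xi(S)=1+\tfrac B2\big(1_{A_L}-\E_{\sup S}1_{A_L}\big)\ \text{ if $S$ is active},\qquad \xi(S)=1\ \text{ otherwise}.
\]
Since $L(3)\le\sup S<L(4)$, we have $\frac12\le\xi(S)\le B$. For active $S$, call $[\sup S,\sup S+5|S|]$ its \emph{window}. Then $\xi(S)$ has conditional mean $1$ at the start of the window and is measurable at its end. The windows of active siblings are disjoint and lie inside their parent.

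Let $S_1,\dots,S_R$ be the children of a grid interval, and write $\xi_i=\xi(S_i)$. Define
\begin{equation}\label{e:pi}
\pi(S_i)=\frac{\xi_i}i\prod_{l=i+1}^R\Big(1-\frac{\xi_l}l\Big),\qquad\text{so that}\qquad R\pi(S_i)=\xi_i\prod_{l=i+1}^R\frac{l-\xi_l}{l-1}.
\end{equation}
These numbers are nonnegative, and their sum telescopes to $1$ because $\xi_1=1$. Set $a_t=\prod_{S\ni t}R\pi(S)$, the product being over grid intervals with $j<J$. Then
\begin{equation}\label{e:mu}
\mu(S)=|S|\prod_{S'\supseteq S}R\pi(S').
\end{equation}
By \eqref{e:pi}, $a_t$ is a product of factors $\xi_i$ and $(l-\xi_l)/(l-1)$ attached to active intervals. Their windows are pairwise disjoint and lie to the right of $t$. Each factor has conditional mean $1$ at the start of its window and is measurable at the end. Conditioning successively, from the last window to the first, gives $\E_ta_t=1$.

\emph{Two properties.} If $S=S(L)=S_i$ is active, we claim that
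\begin{equation}\label{e:two}
\E_{L(B)}\mu(S)\ge\tfrac B4|L|1_{A_L},\qquad \mu(S)\le5\mu(W_L^B).
\end{equation}
In \eqref{e:mu}, the factors whose windows start before $L(B)$ are $\xi_i$ and some of the $(l-\xi_l)/(l-1)$ with $i<l<i+B$. Each of the latter is at least $1-B/l\ge1-\frac1{2B}$, so their product is at least $\frac12$. Also $\xi_i\ge\frac B21_{A_L}$, and $A_L\in\G_{L(B)}$. The product of the remaining factors has conditional mean $1$ at time $L(B)$. This proves the first claim.

For the second, $\xi_i/i\le2B/R$ and $\xi_l/l\ge1/(2R)$, so \eqref{e:pi} gives $\mu(S_i)\le4B\mu(S_l)$ for every $l>i$. The $B-1$ siblings with $B-2\le l-i\le2B-4$ lie in $W_L^B$, and $4B/(B-1)\le5$.

\emph{Conclusion.} The variable $X_L=\sum_{\beta_s\in L}\|\E_{L(B)}k_s-\E_{L(2)}k_s\|$ is $\G_{L(B)}$-measurable, and $|X_L-D_L^2|\le D_L^B$. If $S(L)$ is active, then \eqref{e:two} and $S(L)\subset W_L^2$ give
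\[
\tfrac B4|L|\,\E[1_{A_L}X_L]\le\E[\mu(S(L))X_L]\le\E[\mu(W_L^2)D_L^2]+5\,\E[\mu(W_L^B)D_L^B].
\]
By Lemma \ref{l:basic}, the sum of the right side over $L$ is $O(\V)$ for every $y$. For each $L$, the interval $S(L)$ is active for a proportion at least $1/32$ of the values of $y$. Averaging in $y$ gives $\sum_L|L|\,\E[1_{A_L}X_L]\lesssim\V/B$. Finally $D_L^2\le X_L+D_L^B$, and $\sum_L|L|\,\E D_L^B\lesssim\V/B$ by \eqref{e:basic}.
\end{proof}

\begin{proposition}\label{p:weights}
If $Z_L\ge0$ is $\G_{L(8)}$-measurable and $\E_{L(4)}Z_L^2\le1$, then
\[
\sum_L|L|\,\E[Z_LD_L^2]\lesssim\V.
\]
\end{proposition}

\begin{proof}
We have $Z_L\le4+\sum_{v\ge2}2^{v+1}1_{\{Z_L>2^v\}}$. Apply \eqref{e:basic} to the constant and Lemma \ref{l:rare}, with $B=4^v$, to the $v$th term.
\end{proof}

\subsection{Dyadic form of the inequality}
Let $Q$ be a cube and $N\ge1$. For $0\le n\le N$, let $\D_n$ be its dyadic subcubes of generation $n$, with $\sigma$-algebra $\mathcal F_n$ and conditional expectation $E_n$. Put $\D=\bigcup_{n<N}\D_n$. Given numbers $\delta_I>0$ for $I\in\D$, write $\delta_n=\sum_{I\in\D_n}\delta_I1_I$.

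\begin{definition}\label{d:gauge}
A \emph{gauge} is a family of $\mathcal F_b$-measurable functions $\rho(a,b)\ge0$, $0\le a\le b\le N$, such that $\rho(a,a)=0$, $\rho(a,c)\le\rho(a,b)+\rho(b,c)$, and
\begin{equation}\label{e:moment}
E_\sigma\,\rho(\sigma,\sigma')^{28}\lesssim\lambda^{14}
\end{equation}
whenever $\sigma\le\sigma'$ are stopping times and $\lambda$ is a constant with $\sum_{\sigma\le n<\sigma'}\delta_n\le\lambda$.
\end{definition}

\begin{proposition}\label{p:mart}
Let $\rho$ be a gauge. For $I\in\D$, let $k_I$ and $U_I$ be $\mathcal F_N$-measurable functions supported in $I$, with values in a Banach space and in its dual, respectively. Suppose that
\begin{align}
\sum_{I\supseteq J}\|k_I(x)-k_I(x')\|&\le H_J, && x,x'\in J,\ J\in\D,\label{e:m1}\\
\|E_uU_I\|&\le\rho(n,u)^2, && I\in\D_n,\ n\le u\le N.\label{e:m2}
\end{align}
Then
\[
\sum_{I\in\D}\Big|\int\ip{k_I}{U_I}\Big|\lesssim\sum_{J\in\D}H_J\delta_J|J|.
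\]
\end{proposition}

\begin{proof}
Normalize $|Q|=1$. As in the Dambis--Dubins--Schwarz theorem, we change time so that the step from $I$ to its children lasts $\delta_I$. Put $\beta_n=\sum_{v<n}\delta_v$, and let $\beta_I$ be the value of $\beta_n$ on $I\in\D_n$. Let $\tau(t)=\max\{n\le N:\beta_n\le t\}$ for $t\ge0$, and $\tau(t)=0$ for $t<0$. This is a stopping time because $\beta_{n+1}$ is $\mathcal F_n$-measurable. Set $\G_t=\mathcal F_{\tau(t)}$ and give $k_I$ the birth time $\beta_I$.

For $t\ge0$, a cube $J\in\D$ is an atom of $\G_t$ exactly when $\beta_J\le t<\beta_J+\delta_J$. The other atoms belong to $\D_N$. Every $I$ with $\beta_I\le t$ is a union of atoms. Therefore \eqref{e:m1} gives \eqref{e:V} with
\[
V_t=\sum_{J\in\D}H_J1_J1_{[\beta_J,\beta_J+\delta_J)}(t),\qquad \V=\sum_{J\in\D}H_J\delta_J|J|.
\]

Let $\hat L$ be the dyadic parent of $L$, so that $\hat L(4)\in\{L(7),L(8)\}$. Put
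\[
\sigma_L=\tau(L(4)),\qquad z_L=|L|^{-1/2}\rho(\sigma_L,\sigma_{\hat L})1_{\{\beta_{\sigma_L}\ge\inf L\}},\qquad Z_L=1+z_L^{14}.
\]
The indicated event belongs to $\G_{L(4)}$, and on it $\beta_{\sigma_{\hat L}}-\beta_{\sigma_L}\le8|L|$. So \eqref{e:moment} gives $\E_{L(4)}Z_L^2\lesssim1$. Also $Z_L$ is $\G_{\hat L(4)}$-measurable.

Fix $I\in\D_n$. For $j\in\mathbb Z$, let $L_j$ be the dyadic interval of length $2^j$ containing $\beta_I$, and put $t_j=L_j(4)$ and $d_j=\E_{t_{j+1}}k_I-\E_{t_j}k_I$. On $I$ we have $\tau(t_j)\ge n$, with $\tau(t_j)=n$ for very negative $j$ and $\tau(t_j)=N$ for large $j$. By \eqref{e:m2}, $E_nU_I=0$. Hence \eqref{e:m2} and the triangle inequality for $\rho$ give
\[
\big|\E\ip{k_I}{U_I}\big|=\Big|\sum_j\E\ip{d_j}{\E_{t_{j+1}}U_I}\Big|\le\sum_j\E\Big[\|d_j\|\Big(\sum_{i\le j}2^{i/2}z_{L_i}\Big)^2\Big].
\]
For $v,z\ge0$ we have $2^{-v/2}z^2\le2^{-v/4}+2^{-2v}z^{14}$, as one sees by comparing $z^2$ with $2^{v/4}$. By the Cauchy--Schwarz inequality,
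\[
\Big(\sum_{i\le j}2^{i/2}z_{L_i}\Big)^2\lesssim2^j\sum_{i\le j}2^{-(j-i)/2}z_{L_i}^2\lesssim\sum_{i\le j}2^{2i-j}Z_{L_i}.
\]
Fix $i$, and let $k'=k_I-\E_{L_i(2)}k_I$. For $j\ge i$ we have $\|d_j\|\le\E_{t_{j+1}}\|k'\|+\E_{t_j}\|k'\|$. Moreover $\E_{t_j}Z_{L_i}=Z_{L_i}$ for $j>i$, while $\E_{t_i}Z_{L_i}\lesssim1\le Z_{L_i}$. Thus $\E[Z_{L_i}\|d_j\|]\lesssim\E[Z_{L_i}\|k'\|]$ for all $j\ge i$. Summing first in $j$,
\[
\big|\E\ip{k_I}{U_I}\big|\lesssim\sum_{L\ni\beta_I}|L|\,\E\big[Z_L\|k_I-\E_{L(2)}k_I\|\big].
\]
The sum of the right side over $I$ is $\sum_L|L|\,\E[Z_LD_L^2]$, and Proposition \ref{p:weights} applies.
\end{proof}

\section{Local estimates for H\"ormander forms}\label{s:local}

We now control $\NN_\Lambda$ by the testing quantity $\kappa_\Lambda$. Near the diagonal, the decomposition follows Figiel \cite{Fig} and Beylkin, Coifman and Rokhlin \cite{BCR}. Away from it, we expand the inputs in order of their oscillation instead of their scale.

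\begin{proposition}\label{p:local}
Let $\Lambda$ be a locally bounded H\"ormander form with $\sz_K<\infty$ and all $\bb_j\in\BMO$. Then $\sup_Q\NN_\Lambda(Q)\lesssim\sup_Q\kappa_\Lambda(Q)$. If $\kappa_\Lambda(Q)\to0$ as $Q\to\infty$, then also $\NN_\Lambda(Q)\to0$.
\end{proposition}

\begin{proof}
Fix $Q$. To estimate $\NN_\Lambda(Q)$ it suffices, by local boundedness, to consider real functions $|f_j|\le1_Q$ which are $\mathcal F_N$-measurable for some $N$. Write
\[
f_{j,n}=E_nf_j,\qquad \partial f_{j,n}=f_{j,n+1}-f_{j,n},\qquad q_{j,n}=\prod_{i\ne j}f_{i,n}.
\]
These are functions of a single variable in $Q$. On $Q^{m+1}$ put $F_n(\x)=\prod_jf_{j,n}(x_j)$. We regard $\Lambda$ as a linear functional on the functions on $Q^{m+1}$ which are constant on products of cubes of $\D_N$. The quantity to estimate is $\Lambda(F_N)$.

\emph{Step 1. The numbers $\delta_I$.} For $I\in\D_n$ with $n<N$, let
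\[
\delta_I=\frac1N+\max_j\ \sup_{x,x'\in11I\cap Q}|f_{j,n+1}(x)-f_{j,n+1}(x')|^2\le5.
\]
We claim that $\sum_I\delta_I|I|\lesssim|Q|$. Let $J,J'\in\D_{n+1}$ share a face. The difference of the values of $f_{j,n+1}$ on $J$ and $J'$ is the sum over $v\le n$ of the corresponding differences of $\partial f_{j,v}$. The $v$th difference vanishes unless $J$ and $J'$ have different ancestors in $\D_{v+1}$. Cubes for which this happens fill a proportion $O(2^{v-n})$ of each ancestor. Hence
\[
\Big(\sum_{J,J'}|J|\,\big|f_{j,n+1}|_J-f_{j,n+1}|_{J'}\big|^2\Big)^{1/2}\lesssim\sum_{v\le n}2^{(v-n)/2}\|\partial f_{j,v}\|_2 .
\]
The squares of the right side sum in $n$ to $O(\|f_j\|_2^2)$. The claim follows, since $11I\cap Q$ is a rectangle made of $O(1)$ cubes of $\D_{n+1}$.

\emph{Step 2. The gauges.} For each $j$ define
\begin{align*}
\mathcal A_j(a,b)&=\sum_{a\le n<b}(q_{j,n}-q_{j,a})\,\partial f_{j,n},\\
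\tilde\rho_j(a,b)&=\max\Big\{|f_{j,b}-f_{j,a}|,\ |q_{j,b}-q_{j,a}|,\ |\mathcal A_j(a,b)|^{1/2},\ \max_{a\le n<b}\delta_n^{1/2}\Big\},
\end{align*}
with $\tilde\rho_j(a,a)=0$, and let $\rho_j(a,b)=\max_{a\le v\le b}\tilde\rho_j(a,v)$. This is a version of the homogeneous norm of rough path theory \cite{Lyo}. Chen's identity
\[
\mathcal A_j(a,c)=\mathcal A_j(a,b)+\mathcal A_j(b,c)+(q_{j,b}-q_{j,a})(f_{j,c}-f_{j,b})
\]
shows that $\tilde\rho_j$, and hence $\rho_j$, satisfies the triangle inequality.

To check \eqref{e:moment}, work on an atom of $\mathcal F_\sigma$ with normalized measure. As $|\partial f_{i,n}|^2\le\delta_n$, the Burkholder--Davis--Gundy inequality shows that $\max_{\sigma\le v\le\sigma'}|f_{i,v}-f_{i,\sigma}|$ has $L^{28}$ norm $O(\lambda^{1/2})$. The same holds for $q_j$, since $|f_i|\le1$. A second application shows that $\max_{\sigma\le v\le\sigma'}|\mathcal A_j(\sigma,v)|$ has $L^{14}$ norm $O(\lambda)$. Thus $\rho_j$ is a gauge.

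\emph{Step 3. Near the diagonal.} Call $(I_0,\dots,I_m)\in\D_n^{m+1}$ \emph{near} if the centers are pairwise within distance $2\ell(I_0)$. The parents of a near tuple form a near tuple. Let $n(\x)$ be the first $n<N$ for which the tuple containing $\x$ is not near, and $n(\x)=N$ if there is none. For $n<n(\x)$ define $e_n$ by
\begin{equation}\label{e:en}
F_{n+1}(\x)-F_n(\x)=\sum_j(q_{j,n}\,\partial f_{j,n})(x_j)+e_n(\x),
\end{equation}
and put $e_n(\x)=0$ otherwise. On a near tuple, $\partial f_{i,n}(x_i)$ and $f_{i,n}(x_i)-f_{i,n}(x_j)$ are at most $\delta_{I_0}^{1/2}$ in absolute value. Expanding the product gives $|e_n|\lesssim\delta_{I_0}$. Also $e_n$ is constant on products of children of the $I_i$. By \eqref{e:near},
\begin{equation}\label{e:est1}
\sum_{n<N}|\Lambda(e_n)|\lesssim\sum_{I\in\D}\delta_I\sum_{J\text{ child of }I}\kappa_\Lambda(J)|J|.
\end{equation}

\emph{Step 4. Away from the diagonal.} For $n<N$, the set $\{n(\x)=n\}$ is a union of boxes $I_0\times\dots\times I_m$ with $I_j\in\D_n$. On such a box $\diam\x\ge2\ell(I_0)$, and $I_i\subset11I_j$ for all $i,j$. Fix one box. For $l\in\mathbb Z$ define a stopping time on $I_j$ by
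\[
\tau_j^l=\min\big(\{n\le v<N:|f_{j,v}-f_{j,n}|+\delta_v^{1/2}>2^l\}\cup\{N\}\big),
\]
and let $g_j^l=f_{j,\tau_j^l}(x_j)$. Then
\begin{equation}\label{e:stop}
|f_{j,v}-f_{j,n}|\le2^l\qquad\text{for }n\le v\le\tau_j^l.
\end{equation}
Moreover $\tau_j^l=n$ when $2^l<\delta_{I_j}^{1/2}$, and $\tau_j^l=N$ for large $l$. Telescoping in $l$ and then in $j$,
\[
F_N-F_n=\sum_j\sum_lG_j^l\,(g_j^l-g_j^{l-1}),\qquad G_j^l=\prod_{i<j}g_i^l\prod_{i>j}g_i^{l-1}.
\]
The factor $G_j^l$ does not depend on $x_j$. By the definition of $\mathcal A_j$, this identity can be written
\begin{equation}\label{e:far}
F_N-F_n=\sum_j\Big(U_j+\sum_{n\le v<N}(q_{j,v}\,\partial f_{j,v})(x_j)\Big),
\end{equation}
where
\[
U_j=\sum_l\big(G_j^l-q_{j,n}(x_j)\big)(g_j^l-g_j^{l-1})-\mathcal A_j(n,N)(x_j).
\]
Apply $E_u$ in the variable $x_j$, where $n\le u\le N$. By optional stopping,
\[
E_uU_j=\sum_l(G_j^l-q_{j,n})\big(f_{j,\tau_j^l\wedge u}-f_{j,\tau_j^{l-1}\wedge u}\big)-\mathcal A_j(n,u).
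\]
Suppose that the $l$th term is nonzero. Then $2^l\ge\delta_{I_j}^{1/2}$, so \eqref{e:stop} and $I_i\subset11I_j$ give $|G_j^l-q_{j,n}|\le2m2^l$, and the term is $O(4^l)$. Also $\tau_j^{l-1}<u$, so $2^{l-1}<2\rho_j(n,u)$. Summing the geometric series,
\begin{equation}\label{e:U}
|E_uU_j(\x)|\lesssim\rho_j(n,u)(x_j)^2,\qquad\text{uniformly in the other variables.}
\end{equation}

Set $U_j=0$ where $n(\x)=N$, and fix $j$. For $I\in\D_n$ with $n<N$ and $x_j\in I$, the set $Y_I=\{\hat x_j:n(\x)=n\}$ depends only on $I$. Define functions of $x_j$ with values in $L^1(Q^m)$ and $L^\infty(Q^m)$ by
\[
k_I=E_N\big(1_I(x_j)1_{Y_I}(\hat x_j)K\big),\qquad U_I=1_I(x_j)1_{Y_I}(\hat x_j)U_j .
\]
For fixed $J$, the sets $Y_I$ with $I\supseteq J$ are disjoint, and on them $\diam\x\ge2\ell(J)$ when $x_j\in J$. Hence \eqref{e:m1} holds with $H_J=H(J)$. By \eqref{e:U}, so does \eqref{e:m2}, up to a constant. Proposition \ref{p:mart} gives
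\begin{equation}\label{e:est2}
|\Lambda(U_j)|=\Big|\sum_I\int\ip{k_I}{U_I}\Big|\lesssim\sum_{I\in\D}\delta_I\kappa_\Lambda(I)|I|.
\end{equation}

\emph{Step 5. Summation.} Let $\Pi_j=\sum_{n<N}q_{j,n}\,\partial f_{j,n}$. By \eqref{e:en} and \eqref{e:far},
\[
F_N=F_0+\sum_j\Pi_j(x_j)+\sum_{n<N}e_n+\sum_jU_j.
\]
Here $F_0$ is a constant with $|F_0|\le1$, and $\|\Pi_j\|_2\le|Q|^{1/2}$ by orthogonality. By \eqref{e:test}, these terms contribute $O(\kappa_\Lambda(Q)|Q|)$. With \eqref{e:est1}, \eqref{e:est2} and Step 1, we obtain
\[
|\Lambda(F_N)|\le\sum_Ic_I\kappa_\Lambda(I)|I|,\qquad 0\le c_I\lesssim1,\qquad\sum_Ic_I|I|\lesssim|Q|,
\]
where $I$ runs over all dyadic subcubes of $Q$. Consequently, for every $\eta>0$,
\[
\NN_\Lambda(Q)\lesssim\eta+\frac1{|Q|}\sum_{I:\ \kappa_\Lambda(I)>\eta}\kappa_\Lambda(I)|I|.
\]
The first assertion follows. If $\kappa_\Lambda\to0$, the cubes with $\kappa_\Lambda(I)>\eta$ lie in a fixed ball, with side lengths between two positive constants. The last sum is then bounded independently of $Q$, and it vanishes if $Q$ is very small or misses the ball. So $\limsup_{Q\to\infty}\NN_\Lambda(Q)\lesssim\eta$.
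\end{proof}

\section{Regularization of H\"ormander forms}\label{s:reg}

One regularization serves both to remove the assumption of local boundedness and to approximate compact operators. Let $P_\ep f=\varphi_{(0,\ep)}*f$, and define
\[
\Lambda_\ep(f_0,\dots,f_m)=\Lambda(P_\ep f_0,\dots,P_\ep f_m),\qquad
\Lambda^\ep(f_0,\dots,f_m)=\Lambda_\ep(\theta_\ep f_0,\dots,\theta_\ep f_m).
\]
These forms are given everywhere by the smooth kernels $K_\ep$ and $K^\ep(\x)=K_\ep(\x)\prod_j\theta_\ep(x_j)$. The first is locally bounded. The second is bounded, since $K^\ep\in C_c^\infty$.

\begin{lemma}\label{l:reg}
If $A<\infty$, then $\sz_{K_\ep}+\hh_{K_\ep}(2)+\hh_{K^\ep}(2)+\sup_Q\kappa_{\Lambda_\ep}(Q)\lesssim A$. If $\Lambda$ is also bounded, then $\hh_{K^\ep}(R)\le\hh_K(R/2)+C_\Lambda/R$ for all $R\ge4$ and $\ep>0$.
\end{lemma}

\begin{proof}
When $\diam\x\ge2\ep$, $K_\ep(\x)$ is a fixed average of $K(\x+\mathbf y)$ over $|y_i|<\ep$. When $\diam\x\ge4\ep$, such a shift changes the diameter by a factor of at most $2$. Therefore, for $R\ge4$,
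\begin{equation}\label{e:regfar}
\int_{\diam\x\ge\max(4\ep,R|h|)}|\Delta_h^jK_\ep|\dd\hat x_j\le\hh_K(R/2).
\end{equation}
Also $\int_{\diam\x\le5\ep}|K_\ep|\dd\hat x_j\lesssim\sup\W_\Lambda^{20}$. With Lemma \ref{l:size}, these facts give $\sz_{K_\ep}+\hh_{K_\ep}(4)\lesssim A$, and hence $\hh_{K_\ep}(2)\lesssim A$.

If $\diam\x\ge2|h|$, the difference $\Delta_h^j\prod_i\theta_\ep(x_i)$ is $O(\ep|h|)$ and vanishes unless $\diam\x\le8/\ep$. Thus
\[
\hh_{K^\ep}(R)-\hh_{K_\ep}(R)\lesssim\sup_{0<R|h|\le8/\ep}\ep|h|\,\sz_{K_\ep}\Big(1+\log\frac8{\ep R|h|}\Big)\lesssim\frac AR.
\]
The symbols of $\Lambda_\ep$ are $P_\ep\bb_j$, whose $\BMO$ norms are at most $A$. Finally, $\Lambda_\ep(\varphi_z,\dots,\varphi_z)$ is an average of $K_{\max(t,\ep)}(\x)$ over $|x_i-w|\le\min(t,\ep)$, so it is at most $At^{-md}$ in absolute value. This proves the first assertion.

If $\Lambda$ is bounded, then
\begin{equation}\label{e:grad}
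|K_\ep|+\ep|\nabla K_\ep|\le C_\Lambda\ep^{-md}.
\end{equation}
The region $R|h|\le\diam\x<4\ep$, omitted in \eqref{e:regfar}, then contributes at most $C_\Lambda/R$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:intro}(i)]
Let $A<\infty$. Proposition \ref{p:local} and Lemma \ref{l:reg} give $\NN_{\Lambda^\ep}\le\NN_{\Lambda_\ep}\lesssim A$. Lemma \ref{l:global}, with $R=2$, then gives $\|\Lambda^\ep\|_{\mathbf p}\lesssim A$ for every $\mathbf p$. For $f\in C_c^\infty$ we have $P_\ep(\theta_\ep f)\to f$ in $C_c^\infty$, so $\Lambda$ extends boundedly to $(L^{m+1})^{m+1}$. It follows that $\Lambda^\ep\to\Lambda$ pointwise on $L_c^\infty$, and all the bounds pass to the limit.

The converse is classical. Suppose that \eqref{e:p} holds on $C_c^\infty$ for one tuple. Then $\W_\Lambda^M$ is bounded. For smooth $g$ of mean zero with $|g|\le1_Q$, replacing $\theta_\ep$ by a smooth cutoff of $5Q$ shows that $|\ip g{\bb_j}|\lesssim(C+\hh_K(2))|Q|$. So the mollifications of $\bb_j$ are bounded in $\BMO$, and $\bb_j\in\BMO$.
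\end{proof}

\begin{proposition}\label{p:approx}
Let $\Lambda$ be a bounded H\"ormander form satisfying \eqref{e:tail}, with $\NN_\Lambda(Q)\to0$ as $Q\to\infty$. Then, as $\ep\to0$,
\[
\sup_Q\NN_{\Lambda-\Lambda^\ep}(Q)\to0,\qquad\|\Lambda-\Lambda^\ep\|_{\BMO}\to0,\qquad\|\Lambda-\Lambda^\ep\|_{\mathbf p}\to0\quad\text{for every }\mathbf p.
\]
\end{proposition}

\begin{proof}
By Lemma \ref{l:reg}, $\hh_{K-K^\ep}(R)\to0$ as $R\to\infty$, uniformly in $\ep$. By Lemma \ref{l:global}, it therefore suffices to prove the first limit.

Let $|f_j|\le1_Q$ with $Q=Q_{(w,t)}$, and put $Q'=Q_{(w,t+\ep)}$. Then $|P_\ep(\theta_\ep f_j)|\lesssim(|Q|/|Q'|)1_{Q'}$, so $\NN_{\Lambda^\ep}(Q)\lesssim\NN_\Lambda(Q')$. Given $\eta>0$, choose $0<a<b$ such that $\NN_\Lambda(Q)<\eta$ unless $2a\le t\le b$ and $|w|\le b$. For $\ep<a$ we get $\NN_{\Lambda-\Lambda^\ep}(Q)\lesssim\eta$ unless $a\le t\le b$ and $|w|\le b$.

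For small $\ep$, we have $\theta_\ep=1$ on all the remaining cubes. Changing one argument at a time,
\[
(\Lambda-\Lambda^\ep)(f_0,\dots,f_m)=\sum_j\ip{f_j}{g_j-P_\ep g_j},
\]
where $g_j$ is the image under $T^{*,j}$ of functions in $L_c^\infty$ bounded by $1$. Covering $Q$ by cubes of side $\ep$ gives
\[
\frac1{|Q|}\int_Q|g_j-P_\ep g_j|\lesssim\sup_{\ell(J)=3\ep}\osc_Jg_j.
\]
By \eqref{e:osc} and the hypotheses, the right side tends to $0$ uniformly in the inputs.
\end{proof}

\section{Main result and proof}\label{s:all}

We can now give the full characterization, which contains Theorem \ref{thm:intro}(ii). For $1<p_1,\dots,p_m\le\infty$, define $r$ by $1/r=\sum_{j\ge1}1/p_j$. The \emph{Banach range} consists of the tuples with $1\le r<\infty$.

\begin{theorem}\label{thm:all}
Let $\Lambda$ be a bounded H\"ormander form satisfying \eqref{e:tail}. The following are equivalent.
\begin{itemize}
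\item[A.] For some tuple in the Banach range, $T$ maps $\{(f_1,\dots,f_m):f_j\in L_c^\infty,\ \|f_j\|_{p_j}\le1\}$ to a precompact subset of $L^r$.
\item[B.] For all $\psi^1,\dots,\psi^m\in L_c^\infty$ and all $j$, with $\psi^i_z=t^{-d}\psi^i((\cdot-w)/t)$,
\[
\lim_{z\to\infty}t^{md-d/2}\|T^{*,j}(\psi_z^1,\dots,\psi_z^m)\|_2=0.
\]
\item[C.] Every $\bb_j$ belongs to $\CMO$, and $\lim_{z\to\infty}\W_\Lambda^M(z)=0$ for every $M$.
\item[D.] The forms $\Lambda^\ep$, whose kernels lie in $C_c^\infty$, converge to $\Lambda$ in $\|\cdot\|_{\BMO}$ and in every $\|\cdot\|_{\mathbf p}$.
\item[E.] Every $T^{*,j}$ extends to a compact operator $L^{p_1}\times\dots\times L^{p_m}\to L^r$ throughout the Banach range, and to a compact operator $L^\infty\times\dots\times L^\infty\to\CMO$.
\item[F.] $\lim_{Q\to\infty}\NN_\Lambda(Q)=0$.
\end{itemize}
\end{theorem}

\begin{proof}
C implies F by Lemma \ref{l:size} and Proposition \ref{p:local}. F implies D by Proposition \ref{p:approx}.

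Assume D. The operators associated with $\Lambda^\ep$ act on all locally integrable inputs. They map bounded sets to bounded subsets of $C^1$ supported in a fixed cube, so they are compact between the spaces in E. They are Cauchy in operator norm, because for such kernels the norm can be computed on $L_c^\infty$. Their limits are the extensions required in E. Clearly E implies A.

D also implies B. The quantity in B is at most a constant, depending on the $\psi^i$, times the norm of $T^{*,j}:(L^{2m})^m\to L^2$. So it suffices to treat a $C_c^\infty$ kernel. In that case the quantity is $O(t^{md-d/2}\min(1,t^{-md}))$, and it vanishes when $t$ is bounded and $|w|$ is large.

Assume B. Taking the $\psi^i$ to be translates of $\varphi$, the Cauchy--Schwarz inequality gives $t^{md}K_t(w+ty_0,\dots,w+ty_m)\to0$ for each fixed $\mathbf y$. By \eqref{e:grad} the convergence is uniform for bounded $\mathbf y$, so $\W_\Lambda^M\to0$. The splitting used for \eqref{e:osc} gives
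\[
\osc_Q\bb_j\lesssim|Q|^{-1/2}\|T^{*,j}(1_{3RQ},\dots,1_{3RQ})\|_2+\hh_K(R).
\]
Let $Q\to\infty$ and then $R\to\infty$. This shows $\bb_j\in\CMO$, which proves C.

It remains to show that A implies F. The argument does not use \eqref{e:tail}, and it works for any $0<r<\infty$. If F fails, there are cubes $Q_n\to\infty$ and images $g_n$ under $T$ of functions bounded by $1_{Q_n}$, such that
\begin{equation}\label{e:contra}
\int_{Q_n}|g_n|\ge c|Q_n|,\qquad c>0.
\end{equation}
Along a subsequence, $G_n=|Q_n|^{-1/r}g_n$ converges in $L^r$ to some $G$, and $|Q_n|$ either tends to infinity or stays bounded. In the first case $\|G_n\|_{r+1}\le C_\Lambda|Q_n|^{1/(r+1)-1/r}\to0$, so $G=0$. In the second, the measure of the intersection of $Q_n$ with any fixed ball tends to $0$. In both cases $\|G_n\|_{L^r(Q_n)}\to0$, that is, the mean of $|g_n|^r$ over $Q_n$ tends to $0$. The mean of $|g_n|^2$ is bounded, so H\"older's inequality contradicts \eqref{e:contra}.
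\end{proof}

For general H\"ormander forms we make no claim below $r=1$; compare the failure of the bilinear weak type estimate in \cite{GHS}. Pointwise regularity restores that range. A \emph{modulus} is an increasing subadditive function $\omega$ with $\omega(0)=0$, and it is \emph{Dini} if $\int_0^1\omega(t)\dd t/t<\infty$. Consider the conditions
\begin{equation}\label{e:dini}
|K(\x)|\le\frac{C_K}{(\diam\x)^{md}},\qquad|\Delta_h^jK(\x)|\le\frac{\omega(|h|/\diam\x)}{(\diam\x)^{md}}\quad\text{for }|h|\le\tfrac12\diam\x.
\end{equation}
They imply $\hh_K(R)\lesssim\int_0^{2/R}\omega(t)\dd t/t$, so Theorems \ref{thm:intro} and \ref{thm:all} apply whenever $\omega$ is Dini. Write $\|f\|_{L^p_w}=\|fw\|_p$. Weights $w_1,\dots,w_m$, with product $w$, belong to $A_{\vec p}$ if
\[
\sup_Q|Q|^{-m}\|w\|_{L^r(Q)}\prod_{j=1}^m\|w_j^{-1}\|_{L^{p_j'}(Q)}<\infty.
\]

\begin{theorem}\label{thm:dini}
Let $\Lambda$ be bounded, and let $K$ satisfy \eqref{e:dini} with a Dini modulus. Then in Theorem \ref{thm:all} the tuple in A may be any tuple with $1/m<r<\infty$. Moreover, under A--F every $T^{*,j}$ extends to a compact operator
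\begin{equation}\label{e:spaces}
L^1\times\dots\times L^1\to L^{1/m,\infty}\qquad\text{and}\qquad L^{p_1}_{w_1}\times\dots\times L^{p_m}_{w_m}\to L^r_w,
\end{equation}
for all $1<p_j\le\infty$ with $r<\infty$ and all weights in $A_{\vec p}$.
\end{theorem}

\begin{proof}
We use the following known result. If a bounded form satisfies \eqref{e:dini} with a Dini modulus, then its operators are bounded between the spaces \eqref{e:spaces}. The bounds depend only on those spaces, the modulus, $C_K$, and the norm of the form on $(L^{m+1})^{m+1}$. See \cite{LZ} for finite exponents; infinite exponents follow by extrapolation \cite{LMMOV,Nie}.

Assume A--F. In this proof constants may depend on $\Lambda$, and we may assume $\omega(t)\ge t$. The kernels $K^\ep$ satisfy \eqref{e:dini} uniformly, with a multiple of $\omega$. For $K_\ep$ this follows by averaging when $\diam\x\ge4\ep$ and from \eqref{e:grad} otherwise. The cutoff is harmless because $\ep|h|\lesssim|h|/\diam\x$ wherever it contributes.

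Comparing $K-K^\ep$ at $\x$ with its mean over a box of side $s\diam\x$ gives, for small $s$,
\[
c_\ep:=\sup_\x\,(\diam\x)^{md}|K(\x)-K^\ep(\x)|\lesssim\omega(s)+s^{-(m+1)d}\sup_Q\NN_{\Lambda-\Lambda^\ep}(Q).
\]
By Proposition \ref{p:approx}, $c_\ep\to0$. Thus $K-K^\ep$ satisfies \eqref{e:dini} with constant $c_\ep$ and a modulus $C\min(c_\ep,\omega)$. Choose $a_n>0$ with $\int_0^1\min(a_n,\omega(t))\dd t/t\le4^{-n}$. Then $\tilde\omega=\sum_n2^n\min(a_n,\omega)$ is a Dini modulus, and $\min(c_\ep,\omega)\le2^{-n}\tilde\omega$ once $c_\ep\le a_n$.

In view of D, there are numbers $\lambda_\ep\to\infty$ such that the quoted result applies uniformly to $\lambda_\ep(\Lambda-\Lambda^\ep)$, with modulus $\tilde\omega$. So the operators of $\Lambda^\ep$ converge in the operator norms of \eqref{e:spaces}. They are compact there, because $w_j^{-1}\in L^{p_j'}_{\mathrm{loc}}$ and $w\in L^r_{\mathrm{loc}}$. This proves the second assertion. The first follows from it, since A implies F for every $r$.
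\end{proof}

For H\"older kernels, Theorems \ref{thm:all} and \ref{thm:dini} recover the equivalence of the conditions A, B, C and E in the main theorem of \cite{FGW}, with C tested on translates of one bump instead of wavelets. The wavelet representation of \cite{FGW} cannot hold in our generality, because a finite sum of wavelet forms and paraproducts has a H\"older kernel. Condition D takes its place.

We finish by showing that the regularity assumed for compactness is optimal.

\subsection*{Example}
Let $\omega$ be any modulus which is not Dini. For every $d$ and $m$ we construct a bounded H\"ormander form which satisfies \eqref{e:dini} and C, but not A. In particular, \eqref{e:tail} cannot be dropped from Theorem \ref{thm:all}.

Since $\sum_k\omega(2^{-k})=\infty$, there are consecutive finite blocks $\mathcal I_n$ of positive integers and numbers $0\le c_k\le\omega(2^{-k})$ with $\sum_{k\in\mathcal I_n}c_k=1$. Let $k_n=\min\mathcal I_n$ and $r_n=2^{\max\mathcal I_n}$, and choose pairwise disjoint cubes $Q_n=Q_{(y_n,4r_n)}$. Take a nonnegative $\psi\in C_c^\infty(\R^{md})$ with integral one, supported where the maximum norm lies in $[1,2]$. Let $e(x)=\exp(ix^{(1)})$, where $x^{(1)}$ is the first coordinate of $x$. Define
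\[
G_n(\x)=\theta\Big(\frac{x_0-y_n}{r_n}\Big)\sum_{k\in\mathcal I_n}\frac{c_k}{2^{kmd}}\,\psi\Big(\frac{x_1-x_0}{2^k},\dots,\frac{x_m-x_0}{2^k}\Big),\qquad K=e(x_0-x_1)\sum_nG_n,
\]
and let $\Lambda$ be integration against $K$. The function $G_n$ is supported in $Q_n^{m+1}$, and for all $j$ and $x_j$,
\begin{equation}\label{e:Gn}
\int G_n\dd\hat x_j\le1,\qquad\int|\nabla G_n|\dd\hat x_j\lesssim2^{-k_n},\qquad0\le G_n\lesssim2^{-k_nmd}.
\end{equation}
Thus $\hh_K(2)\le2$, and $\Lambda$ is bounded by H\"older's inequality.

The term of $K$ with index $k$ is supported where $\diam\x\sim2^k$, and both it and its gradient are $O(\omega(2^{-k})2^{-kmd})$. By monotonicity and subadditivity, $\omega(2^{-k})\min(1,|h|)\lesssim\omega(|h|/\diam\x)$ there. So a small multiple of $K$ satisfies \eqref{e:dini}.

Next we verify C. We have $\bb_j(x_j)=\int K\dd\hat x_j$, and at least one of $x_0,x_1$ is integrated. Integrating by parts in that variable gives $|\bb_j|\lesssim2^{-k_n}$ on $Q_n$, while $\bb_j=0$ outside these cubes. Hence $\bb_j$ is continuous and vanishes at infinity, so it lies in $\CMO$. Let $\Lambda'$ be the part of $\Lambda$ with $n\ge n_0$. By \eqref{e:Gn} and an integration by parts in $x_0$,
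\[
\W_{\Lambda'}^M(w,t)\lesssim\min\big\{(2^{-k_{n_0}}t)^{md},\ t^{-1}+2^{-k_{n_0}}\big\}\lesssim2^{-k_{n_0}/2}.
\]
The form $\Lambda-\Lambda'$ has a $C_c^\infty$ kernel, so $\W^M_{\Lambda-\Lambda'}(z)\to0$. As $n_0$ is arbitrary, $\W_\Lambda^M(z)\to0$.

On the other hand,
\[
\Lambda(\bar e1_{Q_n},e1_{Q_n},1_{Q_n},\dots,1_{Q_n})=\int G_n\ge4^{-d}|Q_n|.
\]
So F fails. Since A implies F without \eqref{e:tail}, $T$ is not compact for any tuple with $r<\infty$.

\end{document}
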